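\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\bp{\begin{proof}}
\newcommand\ep{\end{proof}}
\newcommand\Dhat{{\hat\Delta}}
\newcommand\CC{{\mathcal C}}
\newcommand\D{{\mathcal D}}
\newcommand\E{{\mathcal E}}
\newcommand\HH{{\mathcal H}}
\newcommand\K{{\mathcal K}}
\newcommand\LL{{\mathcal L}}
\newcommand\QQ{{\mathcal Q}}
\newcommand\TT{{\mathcal T}}
\newcommand\V{{\mathcal V}}
\newcommand\g{{\mathfrak g}}
\newcommand\C{{\mathbb C}}
\newcommand\GG{{\mathbb G}}
\newcommand\R{{\mathbb R}}
\newcommand\Sp{{\mathbb S}}
\newcommand\T{{\mathbb T}}
\newcommand\Z{{\mathbb Z}}
\newcommand\cl{{\mathsf c}}
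\newcommand\add{{\widetilde{\operatorname{ad}}}}
\newcommand\Alt{\operatorname{Alt}}
\newcommand\End{\operatorname{End}}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\Rep{\operatorname{Rep}}
\newcommand\sgn{\operatorname{sgn}}
\newcommand\tr{\operatorname{tr}}
\newcommand\step[1]{\smallskip\noindent\emph{#1}}

\begin{document}

\title[K-homology class of the Dirac operator]
{K-homology class of the Dirac operator on a quantum group with classical fusion rules}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $G$ be a simply connected semisimple compact Lie group. Neshveyev and Tuset proved that Nagy's KK-equivalence between $C(G)$ and $C(G_q)$ matches the classes of the two Dirac operators. We extend this comparison to every compact quantum group $\GG$ with the fusion rules of $G$, with no assumption on dimensions or amenability. We define a Dirac operator on $\GG$ and an explicit element of $KK(C(G),C_r(\GG))$ which is split injective on K-theory and pulls the Dirac class back to the classical one. For $G_q$ this element is Nagy's equivalence. It is invertible whenever the representations of $\GG$ have the classical dimensions, and also for noncoamenable quantum groups of every Lie type.
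\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a simply connected semisimple compact Lie group of rank $r$. Neshveyev and Tuset~\cite{NT1} defined a Dirac operator $D_q$ on the $q$-deformation $G_q$. In \cite{NT2} they showed, by a homotopy in $q$, that Nagy's KK-equivalence \cite{Na} carries its K-homology class to that of the classical operator $D$. Neshveyev and Yamashita extended this to the twists $G_q^\tau$, which differ from $G_q$ by a cochain on the dual of the maximal torus; see \cite[Theorem~3.7]{NY1} and the remark following it. Many compact quantum groups with the fusion rules of $G$ are not obtained in these ways. One can twist $G$ by a cocycle on the dual of a finite subgroup, and there are also examples whose representations have nonclassical dimensions. For $G=SU(2)$ the latter are the free orthogonal quantum groups, whose K-theory was computed by Voigt \cite{Vo}.

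We prove the comparison theorem for an arbitrary compact quantum group $\GG$ with the fusion rules of $G$. We define a Dirac operator $D_\GG$ and, for irreducible representations $U_1,\dots,U_k$, a class $\beta(U_1,\dots,U_k)$ in the K-theory of the reduced algebra $C_r(\GG)$. It replaces the product $[U_1]\cdots[U_k]$ in $K^*(G)$. If $\chi_1,\dots,\chi_r$ are the fundamental characters, then
$$
\langle\beta(U_1,\dots,U_r),[D_\GG]\rangle=\pm\dim_\GG\det(\partial\chi_{U_a}/\partial\chi_j),
$$
where $\dim_\GG\colon R(G)\to\Z$ is the dimension function of $\GG$. The classes $\beta$ define an element $\gamma_\GG\in KK(C(G),C_r(\GG))$. The main result, Theorem~\ref{tmain}, says that
$$
\gamma_\GG\,[D_\GG]=[D]
$$
and that $\gamma_\GG$ embeds $K^*(G)$ as a direct summand of $K_*(C_r(\GG))$. For $\GG=G_q$ we recover the theorem of \cite{NT2}. We also prove that $\gamma_\GG$ is a KK-equivalence for all $\GG$ with the classical dimension function, and for a class of noncoamenable $\GG$ which has members of every Lie type. Whether $\gamma_\GG$ is always surjective on K-theory is a question of Baum--Connes type which we do not settle.

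\smallskip

Section~\ref{scat} concerns tensor products with representations of large highest weight. The maps used there come from the work of Kazhdan and Lusztig \cite{KL}, and related asymptotics are studied in \cite{VV,BGN}. We need to know that $\Rep\GG$ is a twist of some $\Rep G_q$. For $SU(n)$ this is due to Kazhdan and Wenzl \cite{KW,Jo}, and braided versions for other types are in \cite{TW,MW}. We include a proof for all $G$, which uses a variant of the categorical Poisson boundary \cite{NY2}.

In Section~\ref{shodgkin} we construct the classes $\beta$ from operators of the kind appearing in the quantum Knizhnik--Zamolodchikov equations \cite{FR}.

No path from $G$ to $\GG$ is available, so in Section~\ref{sdirac} we deform the operator instead. Along Slebarski's family \cite{Sl} its low spectrum moves far inside the Weyl chamber, much as in the Dirac families of \cite{FHT}. In Section~\ref{sindex} this reduces the index to a count of lattice points. For $\GG=G$ the nonvanishing of the top degree pairing goes back to Atiyah's approach \cite{At1} to Hodgkin's theorem. Section~\ref{skk} treats invertibility of $\gamma_\GG$.

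\section{Categories with classical fusion rules}\label{scat}

Fix a maximal torus $T\subset G$, simple roots $\alpha_i$, coroots $h_i$ and fundamental weights $\varpi_i$. Let $W$ be the Weyl group, $P\supset Q$ the weight and root lattices, $P_+$ the set of dominant weights, and $\rho=\sum_i\varpi_i$. We order $P$ by dominance, and write $\lambda\to\infty$ if $\lambda(h_j)\to\infty$ for all $j$. The parameter $q$ is a tuple of positive numbers, one for each simple factor of $G$.

Let $\CC$ be a strict rigid C$^*$-tensor category whose simple objects $V_\lambda$, $\lambda\in P_+$, obey the fusion rules of $G$. It is graded by $P/Q$. Multiplying its associator by a cocycle $\omega\in Z^3(P/Q;\T)$ gives a category $\CC^\omega$. For an object $U$, let $\chi_U=\sum_\mu m_U(\mu)e^\mu$ be the character of the corresponding $G$-module. We write $d(U)$ for the intrinsic dimension, $d(\lambda)=d(V_\lambda)$, and $\tr$ for the normalized categorical trace.

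Choose isometries $v_{\lambda,\mu}\colon V_{\lambda+\mu}\to V_\lambda\otimes V_\mu$. Then
$$
(v_{\lambda,\mu}\otimes1)v_{\lambda+\mu,\nu}=\psi(\lambda,\mu,\nu)(1\otimes v_{\mu,\nu})v_{\lambda,\mu+\nu}
$$
for a $3$-cocycle $\psi$ on $P_+$. Since $H^3(P_+;\T)=H^3(P;\T)=\operatorname{Hom}(\wedge^3P,\T)$, we may assume that $\psi$ is a tricharacter of $P$.

Put $M^\mu_\lambda=\CC(V_{\lambda+\mu},V_\lambda\otimes U)$. For large $\lambda$ this Hilbert space has dimension $m_U(\mu)$. For $I\subset P$ let $p^I_\lambda$ be the projection of $V_\lambda\otimes U$ onto the sum of the isotypic components of types $\lambda+\mu$, $\mu\in I$. For $\eta\in P_+$, $x\in\CC(V_\lambda\otimes U,V_\lambda\otimes U')$ and $g\in M^\mu_\lambda$ define
$$
\Theta_\eta(x)=(v_{\eta,\lambda}^*\otimes1)(1\otimes x)(v_{\eta,\lambda}\otimes1),\qquad
{}^\eta g=(v_{\eta,\lambda}^*\otimes1)(1\otimes g)v_{\eta,\lambda+\mu}.
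$$
Note that $\Theta_\eta\Theta_{\eta'}=\Theta_{\eta+\eta'}$. The sign $\approx$ means that the difference tends to zero in norm as $\lambda\to\infty$, uniformly in $\eta$ and in morphisms of norm at most one.

\begin{lemma}\label{lasym}
{\rm(i)} If $I\subset P$ is a lower set, then $\Theta_\eta(p^I_\lambda)\le p^I_{\eta+\lambda}$ and $\tr p^I_\lambda\le\tr p^I_{\eta+\lambda}$.

{\rm(ii)} We have $\Theta_\eta(p^\mu_\lambda)\approx p^\mu_{\eta+\lambda}$ for every $\mu$.

{\rm(iii)} The maps $M^\mu_\lambda\to M^\mu_{\eta+\lambda}$, $g\mapsto{}^\eta g$, are asymptotically unitary, uniformly in $\eta$, and
$$
(v_{\eta,\lambda}\otimes1)\,{}^\eta g\approx(1\otimes g)v_{\eta,\lambda+\mu},\qquad \Theta_\eta(x)\,{}^\eta g\approx{}^\eta(xg).
$$
\end{lemma}

\bp
The highest weights in $V_\eta\otimes V_{\lambda+\mu}$ are at most $\eta+\lambda+\mu$. So the positive contraction $\Theta_\eta(p^I_\lambda)$ is supported under $p^I_{\eta+\lambda}$. The partial trace of $v_{\eta,\lambda}v_{\eta,\lambda}^*$ over $V_\eta$ is a scalar, so $\Theta_\eta$ preserves $\tr$. This proves (i).

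The increasing net $\tr p^I_\lambda$ converges, so the trace of $p^I_{\eta+\lambda}-\Theta_\eta(p^I_\lambda)\ge0$ tends to zero uniformly in $\eta$. If $V_{\nu'}\subset V_\nu\otimes U$, then $d(\nu)\le d(\nu')d(U)$ by Frobenius reciprocity. Hence every nonzero projection in $\End(V_\nu\otimes U)$ has trace at least $d(U)^{-2}$, and the difference tends to zero in norm. Taking $I=\{\le\mu\}$ and $I=\{<\mu\}$ gives (ii).

For $g'\in M^\mu_{\eta+\lambda}$ the morphism $(1\otimes g^*)(v_{\eta,\lambda}\otimes1)g'$ is a multiple of $v_{\eta,\lambda+\mu}$, with coefficient $({}^\eta g)^*g'$. Summing over an orthonormal basis of $M^\mu_\lambda$, we get
$$
\sum_g|({}^\eta g)^*g'|^2=g'^*\Theta_\eta(p^\mu_\lambda)g'\approx g'^*g'.
$$
The two spaces have the same dimension for large $\lambda$, so $g\mapsto{}^\eta g$ is asymptotically unitary. Now $(v_{\eta,\lambda}\otimes1)\,{}^\eta g$ is an orthogonal projection of $(1\otimes g)v_{\eta,\lambda+\mu}$ and has almost the same norm. This gives the first formula in (iii), which implies the second.
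\ep

The lemma also applies to $\CC$ with the reversed tensor product. It then concerns the morphisms
$$
f^\eta=(1\otimes v^*_{\lambda,\eta})(f\otimes1)v_{\lambda+\mu,\eta},\qquad f\in\CC(V_{\lambda+\mu},U\otimes V_\lambda).
$$

\begin{proposition}\label{pcat}
There are $q$, a cocycle $\omega\in Z^3(P/Q;\T)$ and a unitary monoidal equivalence $\CC\simeq(\Rep G_q)^\omega$ which preserves highest weights.
\end{proposition}

\bp
\emph{Step 1: the maximal torus.} Let $\TT(U,U')$ consist of the bounded families $x_\lambda\in\CC(V_\lambda\otimes U,V_\lambda\otimes U')$ with $\Theta_\eta(x_\lambda)\approx x_{\eta+\lambda}$, modulo the families tending to zero. By Lemma~\ref{lasym}(iii) the maps $\Theta_\eta$ are asymptotically isometric and multiplicative. So $\TT$ is a C$^*$-category, and it contains $\CC$ as the families $1\otimes x$.

A single morphism $x\in\CC(V_\lambda\otimes U,V_\lambda\otimes U')$ defines the family $(\Theta_\eta(x))_\eta$ on $\lambda+P_+$, whose class we denote by $\langle x\rangle$. The images of the maps $\langle\cdot\rangle$ increase with $\lambda$ and have dense union. Hence these maps are bijective for large $\lambda$, and they are asymptotically isometric and multiplicative. It follows that $\TT(U,U)$ is a sum of matrix algebras of sizes $m_U(\mu)$, with units $p^\mu=(p^\mu_\lambda)_\lambda$.

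Extend a family $x$ to a natural transformation $(x_Z)_{Z\in\CC}$ and put
$$
(x\otimes1_Y)_\lambda=x_\lambda\otimes1_Y,\qquad(1_Y\otimes x)_\lambda=x_{V_\lambda\otimes Y}.
$$
The second family belongs to $\TT$. Indeed, for $g\colon V_{\lambda+\mu}\to V_\lambda\otimes Y$ and $g'\colon V_{\lambda+\mu'}\to V_\lambda\otimes Y$, Lemma~\ref{lasym}(iii) gives
$$
({}^\eta g'\otimes1)^*\Theta_\eta(x_{V_\lambda\otimes Y})({}^\eta g\otimes1)\approx(g'^*g)\,\Theta_\eta(x_{\lambda+\mu})
\approx({}^\eta g'\otimes1)^*x_{V_{\eta+\lambda}\otimes Y}({}^\eta g\otimes1).
$$
The interchange law holds by naturality. After adding subobjects, $\TT$ becomes a rigid C$^*$-tensor category with simple objects $\C_\mu$, $\mu\in P$. Since $p^\mu\otimes p^\nu\le p^{\mu+\nu}$, the nonzero object $\C_\mu\otimes\C_\nu$ is a multiple of $\C_{\mu+\nu}$. The multiplicity is one because $\chi_{U\otimes Y}=\chi_U\chi_Y$. Thus $\TT$ is $\Rep T$ twisted by a $3$-cocycle on $P$, and we can speak of weights. If $t_\lambda$ is the projection onto the highest weight line of $V_\lambda$, the definitions give
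\begin{equation}\label{ecompr}
(t_\lambda\otimes1)x(t_\lambda\otimes1)=t_\lambda\otimes\langle x\rangle\quad\text{for }x\in\CC(V_\lambda\otimes U,V_\lambda\otimes U').
\end{equation}

\step{Step 2: ratios of dimensions.} By Lemma~\ref{lasym}(i) the traces $\tr p^\mu_\lambda$ converge. Hence the limit $\kappa(\mu)=\lim_{\lambda\to\infty}d(\lambda+\mu)/d(\lambda)$ exists. It is a positive character of $P$, and $d(U)=\chi_U(\kappa)$. Therefore $\lim_nd(n\nu)^{1/n}=\max_{w\in W}\kappa(w\nu)$ for $\nu\in P_+$. For regular $\nu$ the left side equals $\kappa(\nu)$. Since $\log\kappa$ is linear, the maximum equals $\kappa(\nu)$ for all $\nu\in P_+$.

Fix $i$ and write $\alpha=\alpha_i$, $\varpi=\varpi_i$, $P^i=\{\lambda\in P:\lambda(h_i)=0\}$ and $P^i_+=P^i\cap P_+$. A limit \emph{along the wall} is one over $\lambda\in P^i_+$ with $\lambda(h_j)\to\infty$ for $j\ne i$. For $\mu(h_i)\ge0$ put $\chi^i_\mu=e^\mu+e^{\mu-\alpha}+\dots+e^{\mu-\mu(h_i)\alpha}$, and write $\chi_U=\sum_\mu n_U(\mu)\chi^i_\mu$. Far along the wall $\dim M^\mu_\lambda=n_U(\mu)$. As before, $d(\lambda+\mu)/d(\lambda)$ has a limit $\kappa_i(\mu)$ along the wall. We claim that
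\begin{equation}\label{ekappa}
\kappa_i(\mu)=\chi^i_\mu(\kappa).
\end{equation}

For $\lambda\in P^i_+$ and $\mu\in P_+$ we have $\chi_{V_{\lambda+\mu}}\ge\chi_{V_\lambda}\chi^i_\mu$ coefficientwise. To see this, realize the classical modules as matrix coefficients at highest weight vectors, so that the Cartan product is multiplication of analytic functions on $G$. The functions of type $\lambda$ are constant on the left cosets of the root subgroup $SU(2)$ of $\alpha$. The functions of type $\mu$ belonging to the string of weights $\mu-k\alpha$ are linearly independent on this subgroup, hence on nearby cosets. So multiplication is injective on the tensor product of these two spaces.

Thus $\kappa_i(\mu)\ge\chi^i_\mu(\kappa)$ for $\mu\in P_+$. If $\nu\in P^i_+$ and $\nu(h_j)>0$ for $j\ne i$, then $\kappa_i(\mu+\nu)=\kappa_i(\mu)\kappa_i(\nu)$ and $\kappa_i(\nu)=\lim_nd(n\nu)^{1/n}=\kappa(\nu)$. So the inequality holds whenever $\mu(h_i)\ge0$. Multiplied by $n_U(\mu)$ and summed over $\mu$, both sides give $d(U)$. This proves \eqref{ekappa}.

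\step{Step 3: rank one subcategories.} Let $t_Z\in\TT(Z,Z)$ be the projection, natural in $Z\in\CC$, which on $V_\nu$ projects onto the weights in $\nu+\Z\alpha$. For $\lambda\in P^i_+$ we have $t_{V_\lambda}=t_\lambda$. We claim that along the wall
\begin{equation}\label{etop}
\|t_{V_\lambda\otimes U}-t_\lambda\otimes1\|\to0.
\end{equation}
Let $\ell$ be the linear functional with $\ell(\alpha_j)=1-\delta_{ij}$. Lemma~\ref{lasym}(i) gives $\langle p_\lambda^{\{\ell\le c\}}\rangle\le p^{\{\ell\le c\}}$. By \eqref{ekappa}, the value of the faithful state $\lim\tr$ of $\TT(U,U)$ on the difference tends to zero along the wall. Hence $\langle p_\lambda^{\{\ell=c\}}\rangle\to p^{\{\ell=c\}}$. By \eqref{ecompr}, the projection $t_\lambda\otimes p^{\{\ell=c\}}$ then lies asymptotically under $p_\lambda^{\{\ell=c\}}$. On its weights $\ell$ equals $\ell(\lambda)+c$, so it lies asymptotically under $t_{V_\lambda\otimes U}$. Both projections in \eqref{etop} have rank $\sum_\mu m_U(\mu)$, and the claim follows.

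The map $x\mapsto xt_{V_\lambda\otimes U}$ is isometric and multiplicative on morphisms of $\CC$. By \eqref{ecompr} and \eqref{etop}, the same is asymptotically true of $\langle\cdot\rangle$ along the wall. The images of $\langle\cdot\rangle$ for $\lambda\in P^i_+$ therefore stabilize to a C$^*$-category $\LL$ with $\CC\subset\LL\subset\TT$.

Clearly $\LL$ is stable under $x\mapsto x\otimes1_Y$. For the other side, fix $\lambda\in P^i_+$ and $x\in\CC(V_\lambda\otimes U,V_\lambda\otimes U')$. For $\eta$ far along the wall there is an isometry $j\colon V_{\eta+\lambda}\otimes Y\to V_\eta\otimes Y\otimes V_\lambda$ onto the sum of the Cartan components of the objects $V_{\eta+\mu}\otimes V_\lambda$. With $t=t_{V_{\eta+\lambda}\otimes Y}$, comparing weights gives $jt=(1\otimes1\otimes t_\lambda)jt$. Hence $y=(j^*\otimes1)(1\otimes1\otimes x)(j\otimes1)$ satisfies $(t\otimes1)y(t\otimes1)=t\otimes\langle x\rangle$. By \eqref{etop}, $\langle y\rangle\to1_Y\otimes\langle x\rangle$. So $\LL$ is a tensor category.

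We add subobjects to $\LL$. They have duals, since the objects of $\CC$ do. Applying \eqref{etop} to minimal projections shows that $\LL$ has one simple object $L_\mu$ for each $\mu$ with $\mu(h_i)\ge0$, and that its character is $\chi^i_\mu$. In particular $L_\lambda=\C_\lambda$ for $\lambda\in P^i$. Put $X=L_\varpi$ and $\delta=2\varpi-\alpha\in P^i$. Then $X\otimes X\cong L_{2\varpi}\oplus\C_\delta$. The embedding $\C_\delta\to X\otimes X$ exhibits $X\otimes\C_{-\delta}$ as a dual of the simple object $X$. So its components in $\C_\varpi\otimes\C_{\varpi-\alpha}$ and in $\C_{\varpi-\alpha}\otimes\C_\varpi$ are both nonzero.

\step{Step 4: a fiber functor.} Choose isomorphisms exchanging any two of $\C_\lambda,\C_\mu,\C_\nu$. The two resulting maps $\C_\lambda\otimes\C_\mu\otimes\C_\nu\to\C_\nu\otimes\C_\mu\otimes\C_\lambda$ differ by a scalar $\Alt(\lambda,\mu,\nu)$, independent of the choices. This is the alternating tricharacter classifying the associator of $\TT$.

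Let $\lambda,\mu\in P^i$ and choose isomorphisms in $\LL$ exchanging any two of $\C_\lambda,\C_\mu,X$. Simplicity of $\C_\lambda\otimes\C_\mu\otimes X$ gives $\Alt(\lambda,\mu,\varpi)=\Alt(\lambda,\mu,\varpi-\alpha)$. Moving $\C_\lambda$ past $X\otimes X$ commutes with the isotypic projection onto $\C_\delta$. This projection has a nonzero component exchanging $\C_\varpi$ and $\C_{\varpi-\alpha}$, so $\Alt(\lambda,\varpi,\varpi-\alpha)=1$. Since $P=P^i\oplus\Z\varpi$, we get $\Alt(\cdot,\cdot,\alpha)=1$.

This holds for every $i$. So $\Alt$ descends to $P/Q$, where it is the antisymmetrization of a tricharacter. After twisting all our categories by a $3$-cocycle on $P/Q$, we may therefore assume that $\TT=\Rep T$. Objects of $\CC$ are now $P$-graded Hilbert spaces. We write $\Dhat$ for the coproduct on the endomorphism algebra of this fiber functor.

\step{Step 5: Chevalley generators.} Let $\xi_\pm\in X$ be unit vectors of weights $\varpi$ and $\varpi-\alpha$. The copy of $\C_\delta$ is spanned by $\tau=\xi_+\otimes\xi_--z\,\xi_-\otimes\xi_+$ with $z\ne0$. For $\lambda\in P^i$, the isomorphism $\C_\lambda\otimes X\to X\otimes\C_\lambda$ in $\LL$ that fixes $\xi_+$ multiplies $\xi_-$ by a phase $k(\lambda)$. Extend $k$ to a homomorphism $P\to\C^*$ by $k(\varpi)=z$. The morphism $(1\otimes\tau^*)(\tau\otimes1)$ multiplies $\xi_+$ by $-\bar z$ and $\xi_-$ by $-z$. Hence $k(\delta)=z/\bar z$ and $k(\alpha)=|z|^2$.

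Define $E$ on $X$ by $E\xi_-=\xi_+$ and $E\xi_+=0$, let it be zero on the objects $\C_\lambda$, $\lambda\in P^i$, and extend it to tensor words in these objects by
$$
\Dhat(E)=E\otimes1+k\otimes E.
$$
It commutes with $\tau$, with $\tau^*$, with the above isomorphisms and with $\C_\lambda\otimes\C_\mu\cong\C_{\lambda+\mu}$. These generate all morphisms between words. Indeed, the Temperley--Lieb diagrams built from them have distinct leading terms, so they are linearly independent, and their number is the dimension given by the fusion rules. Every $L_\mu$ occurs in a word, so $E$ is an endomorphism of the fiber functor on $\LL$, and hence on $\CC$. We now write $E_i,k_i$ for $E,k$.

Let $\xi_i\in V_{\varpi_i}$ be a highest weight vector, so that $E_iE_i^*\xi_i=\xi_i$. For $i\ne j$ put $\xi=\xi_j\otimes\xi_i\otimes\xi_j$, $\zeta=E_j^*\xi_j\otimes\xi_i\otimes\xi_j$ and $\zeta'=\xi_j\otimes\xi_i\otimes E_j^*\xi_j$. Discarding terms whose weights do not occur, we find that $E_j^*\xi$ and $E_iE_j^*E_i^*\xi$ are nonzero multiples of
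$$
\zeta+\bar k_j(\varpi_i+\varpi_j)\zeta'\qquad\text{and}\qquad\zeta+k_i(\alpha_j)\bar k_j(\varpi_i+\varpi_j-\alpha_i)\zeta'.
$$
Both lie in the same one-dimensional weight space of $V_{\varpi_i+2\varpi_j}$, so $k_i(\alpha_j)=\overline{k_j(\alpha_i)}$. It follows that the characters $|k_i|$ are the usual elements $K_i=q_i^{h_i}$ for some tuple $q$. It also follows that the bicharacter $u$ on $Q\times P$ with $u(\alpha_i,\cdot)=k_i/|k_i|$ is alternating on $Q$.

Choose a unitary bicharacter $b$ on $Q\times P$ with $b(\beta,\beta')=(ub)(\beta',\beta)$ for $\beta,\beta'\in Q$. This condition allows us to define $c\colon P\times P\to\T$, starting from coset representatives, such that
$$
c(\mu+\beta,\nu)=\overline{b(\beta,\nu)}\,c(\mu,\nu),\qquad c(\mu,\nu+\beta)=\overline{(ub)(\beta,\mu)}\,c(\mu,\nu)\qquad(\beta\in Q).
$$
These identities show that the coboundary of $c$ descends to $P/Q$. So replacing $\Dhat$ by $c\Dhat(\cdot)c^*$ twists $\CC$ by another $3$-cocycle on $P/Q$. If we also replace $E_i$ by $q_i^{1/2}E_i\,b(\alpha_i,\cdot)$, we get $\Dhat(E_i)=E_i\otimes1+K_i\otimes E_i$.

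Put $F_i=E_i^*K_i^{-1}$ and $Z=[E_i,F_j]-\delta_{ij}[h_i]_{q_i}$. Then $\Dhat(Z)=Z\otimes K_j^{-1}+K_i\otimes Z$. If $i=j$, then $Z$ vanishes on $X$ and on the objects $\C_\lambda$, so $Z=0$. If $i\ne j$, then $Z$ and $Z^*$ kill all highest weight vectors. By \eqref{ecompr}, $Z$ therefore commutes with every $\langle x\rangle$, that is, with $\End_T(U)$. It has nonzero weight, so again $Z=0$.

By unitarity, the highest weight vector of $V_\lambda$ generates a simple highest weight module for these relations. Such a module is unique, so it is the simple $U_q\g$-module of highest weight $\lambda$. By dimension it is all of $V_\lambda$. We obtain a unitary tensor functor from the twisted category to $\Rep G_q$ which is bijective on simple objects.
\ep

\section{Hodgkin classes}\label{shodgkin}

From now on $\GG$ is a compact quantum group with the fusion rules of $G$, $A=C_r(\GG)$ and $\CC=\Rep\GG$. A representation is a unitary $U\in B(H_U)\otimes\C[\GG]$, and $H_\lambda$ is the space of $V_\lambda$. The ring homomorphism $\dim_\GG\colon R(G)\to\Z$ sends $\chi_U$ to $\dim H_U$. We fix an equivalence as in Proposition~\ref{pcat}, taking the identity if $\GG=G_q$. The results hold for any choice of it and of the other auxiliary data below.

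Let $U_1,\dots,U_k$ be irreducible representations. Let each $U_a$ act on its own leg of $H=H_{U_1}\otimes\dots\otimes H_{U_k}$. The braiding of $\Rep G_q$ gives isomorphisms $U_a\otimes U_b\to U_b\otimes U_a$ in $\CC$ for $a<b$. Composing with the flip we get invertible operators $R_{ab}\in B(H)$, acting on the legs $a$ and $b$, such that
\begin{equation}\label{eRTT}
R_{ab}U_aU_b=U_bU_aR_{ab},\qquad R_{ab}R_{ac}R_{bc}\doteq R_{bc}R_{ac}R_{ab}\qquad(a<b<c).
\end{equation}
Here $\doteq$ means equality up to a phase. The phase in \eqref{eRTT} is a product of values of $\omega^{\pm1}$.

Put $R_{ba}=R_{ab}^{-1}$. For a word $\sigma$ in distinct letters let $U_\sigma$ be the product of the $U_a$ in that order. If $\sigma$ contains all $k$ letters, a sequence of adjacent transpositions leading from $1\cdots k$ to $\sigma$ gives an operator $R_\sigma$ with $R_\sigma U_{1\cdots k}=U_\sigma R_\sigma$. By \eqref{eRTT} it is independent of the sequence up to a phase.

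\begin{lemma}\label{lY}
Let $\sigma$ be an ordering of $I\subset\{1,\dots,k\}$ and $\tau$ an ordering of its complement. Up to a phase,
$$
Y_I=R_{\sigma\tau}^{-1}U_\sigma R_{\tau\sigma}
$$
depends only on $I$. The operators $Y_a=Y_{\{a\}}$ commute up to phases, and $Y_I\doteq\prod_{a\in I}Y_a$.
\end{lemma}

\bp
Reordering $\tau$ or $\sigma$ multiplies $R_{\sigma\tau}$ and $R_{\tau\sigma}$ on the left by the same operator, up to phases. In the first case this operator commutes with $U_\sigma$. In the second it conjugates $U_\sigma$ to the reordered product. This proves the first claim. The others follow from the next identity, where $a\notin I$ and $\tau$ orders the complement of $I\cup\{a\}$:
$$
Y_aY_I\doteq R_{a\sigma\tau}^{-1}U_aR_{\sigma\tau a}\,R_{\sigma\tau a}^{-1}U_\sigma R_{\tau a\sigma}\doteq Y_{I\cup\{a\}}.
$$
\ep

Choose real numbers $\theta_{ab}$ with $Y_aY_b=e^{i\theta_{ab}}Y_bY_a$ for $b<a$, taking $\theta_{ab}=0$ when possible. Consider the continuous maps $\xi\colon[0,1]^k\to H\otimes A$ satisfying
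\begin{equation}\label{eglue}
\xi(x)=e^{i\sum_{b<a}\theta_{ab}x_b}\,Y_a\,\xi(x+e_a)\quad\text{whenever }x_a=0.
\end{equation}
These conditions are consistent on the faces of codimension two. So they define a bundle of finitely generated free $A$-modules over $\T^k$. We let
$$
\beta(U_1,\dots,U_k)\in K_k(A)
$$
be its \emph{top component}, by which we mean the slant product of its class in $K_0(C(\T^k)\otimes A)$ with the fundamental class of $\T^k$. For $I\subset\{1,\dots,r\}$ let $\beta_I$ be the class defined by the representations $V_{\varpi_i}$, $i\in I$, in increasing order. In particular $\beta_\emptyset=[1]$.

For $\GG=G$ we have $Y_a=U_a$, and the bundle is a tensor product of bundles over $\T\times G$. Hence $\beta(U_1,\dots,U_k)=\pm[U_1]\cdots[U_k]$. By Hodgkin's theorem \cite{Ho} the $\beta_I$ form a basis of the free abelian group $K^*(G)$. By the universal coefficient theorem there is a unique
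$$
\gamma_\GG\in KK(C(G),A)
$$
which maps each class $\beta_I$ of $G$ to the class $\beta_I$ of $\GG$.

\begin{remark}\label{rNagy}
For $\GG=G_q$, $q>0$, the matrix coefficients of the $U_a$ are continuous sections of the field $(C(G_q))_q$, and the $R$-matrices are continuous in $q$ \cite[Sections~1 and~2]{NT2}. So the $\beta_I$ lift to the algebra of continuous sections over an interval containing $1$ and $q$. Therefore $\gamma_{G_q}$ is Nagy's equivalence $[ev_1]^{-1}[ev_q]$.
\end{remark}

\section{Localization of the Dirac operator}\label{sdirac}

Let $\{x_j\}$ be a basis of the real Lie algebra of $G$ with $(x_j,x_l)=-\delta_{jl}$. Let $\gamma$ be the Clifford action on a spinor module $\Sp$, with $\gamma(x_j)^2=-1$, and let $\add$ be the associated representation of $\g$ on $\Sp$. As a $G$-module, $\Sp$ is the tensor product of the simple module of highest weight $\rho$ with its space $S_0$ of highest weight vectors. For $\eta\in P\otimes\R$ let $h_\eta$ be the corresponding Cartan element and put $\cl(\eta)=-\gamma(h_\eta)|_{S_0}$. These self-adjoint operators satisfy $\cl(\eta)^2=|\eta|^2$ and make $S_0$ an irreducible Clifford module. If $r$ is even, $\Sp$ and $S_0$ are graded by chirality. Consider the family \cite{Sl}
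$$
\D_s=\sum_j\Big(x_j\otimes\gamma(x_j)+\frac{1+s}3\otimes\gamma(x_j)\add(x_j)\Big),\qquad s\in\R.
$$
The Levi-Civita operator $D$ corresponds to $s=1/2$ and Kostant's operator to $s=0$.

\begin{lemma}\label{lsquare}
On the component of type $\lambda+\mu$ of the classical module $V_\lambda\otimes\Sp$ we have
$$
\D_s^2=|\lambda+\rho+s\mu|^2+(s^2-s)(|\rho|^2-|\mu|^2).
$$
On the component $V_{\lambda+\rho}\otimes S_0$ we have $\D_s=1\otimes\cl(\lambda+(1+s)\rho)$.
\end{lemma}

\bp
Both sides of the first identity are quadratic in $s$. For $s=0$ it is Kostant's formula \cite{Ko}. Taking $\lambda=0$ in that formula shows that the leading coefficients agree. For $s=1/2$ it is the Weitzenb\"ock formula $\D_{1/2}^2=\frac12|\lambda+\mu+\rho|^2+\frac12|\lambda+\rho|^2-\frac14|\rho|^2$, see \cite[Section~2]{NT1}.

On vectors of weight $\lambda+\rho$ the root terms of $\sum_jx_j\otimes\gamma(x_j)$ vanish. So there $\D_s=\cl(\lambda)+(1+s)z$ for a self-adjoint $z$ independent of $\lambda$. The identity $(\cl(\lambda)+z)^2=|\lambda+\rho|^2$ is polynomial in $\lambda$, and for $\lambda=-\rho$ it gives $z=\cl(\rho)$.
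\ep

We have $L^2(\GG)=\bigoplus_\lambda\bar H_\lambda\otimes H_\lambda$. Here $H_\lambda$ has its given scalar product, while that of $\bar H_\lambda$ is modified by the Woronowicz character and the factor $d(\lambda)^{-1}$. A matrix coefficient $a=\bar\xi\otimes\zeta$ of $U$ acts by
\begin{equation}\label{emult}
a(\bar\xi'\otimes\zeta')=\sum_\mu\sum_f\overline{f^*(\xi\otimes\xi')}\otimes f^*(\zeta\otimes\zeta'),
\end{equation}
where $f$ runs through an orthonormal basis of $\CC(V_{\lambda+\mu},U\otimes V_\lambda)$. Morphisms intertwine Woronowicz characters, and $d(\lambda)\le d(U)d(\lambda+\mu)$. So the map $\bar\xi'\mapsto\overline{f^*(\xi\otimes\xi')}$ has norm at most $C\|f\|$, with $C$ independent of $\lambda$. The same estimate holds for morphisms into $V_\lambda\otimes U'$ and into $U\otimes V_\lambda\otimes U'$. In particular, right multiplication by an element of $\C[\GG]$ is bounded.

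A natural family $x_V\in\End(V\otimes S)$ defines an operator $x$ on $L^2(\GG)\otimes H_S$, acting on the legs $H_\lambda\otimes H_S$. By \eqref{emult},
\begin{equation}\label{ecomm}
[1\otimes x,U]=U\,(x_{U\otimes V_\lambda}-1\otimes x_{V_\lambda})\quad\text{on }H_U\otimes(\bar H_\lambda\otimes H_\lambda)\otimes H_S.
\end{equation}

By Proposition~\ref{pcat} and the existence of unitary Drinfeld twists \cite{KL,NT1}, $\CC$ is unitarily equivalent to $\Rep G$ with associator $\omega\Phi$. Here $\Phi$ is the product of the KZ-associators of the simple factors. Let $S=V_\rho\otimes S_0$ correspond to $\Sp$. Then $\D_s$ defines a natural endomorphism of $V\otimes S$, and so a self-adjoint operator $D_{\GG,s}$ on $L^2(\GG)\otimes H_S$. We put
$$
D_\GG=D_{\GG,1/2}.
$$
For $\GG=G_q$ this is the operator $D_q$ of \cite{NT1}. For transport of spectral triples along monoidal equivalences in general, see \cite{DS}.

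\begin{proposition}
The operator $D_\GG$ has compact resolvent and bounded commutators with $\C[\GG]$. So it defines a class $[D_\GG]\in KK_r(A,\C)$.
\end{proposition}

\bp
The first claim follows from Lemma~\ref{lsquare}. For irreducible $U$ the cocycle $\omega$ is a scalar on $U\otimes V_\lambda\otimes S$. So the difference in \eqref{ecomm} corresponds to $(\Dhat\otimes\iota)(\D_{1/2})-\Phi^*(1\otimes\D_{1/2})\Phi$. By \cite[Proposition~3.6]{NT1}, applied to each simple factor, the commutator of $\Phi$ with $1\otimes\sum_jx_j\otimes\gamma(x_j)$ is bounded uniformly in $\lambda$. The remaining terms are clearly bounded.
\ep

We next describe the limit of $D_{\GG,s}$ as $s\to-\infty$. Put $\HH_\lambda=\bar H_\lambda\otimes H_{\lambda+\rho}$ and $\HH=\bigoplus_\lambda\HH_\lambda$. Let $\K$ be the algebra of compact operators on $\ell^2$ and $\QQ=\prod_n\K/\bigoplus_n\K$. Since $K_1(\bigoplus_n\K)=0$, taking ranks gives a homomorphism $K_0(\QQ)\to\prod_n\Z/\bigoplus_n\Z$.

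For $\eta\in P$, the bounded sequences of operators $\ell^2\to\HH_{n\rho+\eta}$, modulo null sequences, form a finitely generated projective Hilbert $\QQ$-module $\E_\eta$. Let $\E=\bigoplus_{\eta\in P}\E_\eta$, and let $\Lambda$ be the $P$-valued operator equal to $\eta$ on $\E_\eta$. A bounded operator on $\HH$ has degree $\mu$ if it maps each $\HH_\lambda$ to $\HH_{\lambda+\mu}$. Such operators act on $\E$, and we let $N$ be the C$^*$-algebra which they generate there. The operator $\cl(\Lambda)$ on $\E\otimes S_0$ has compact resolvent and bounded commutators with the generators. It therefore defines an index map
$$
\Ind\colon K_r(N)\to K_0(\QQ)\to{\textstyle\prod_n\Z/\bigoplus_n\Z}.
$$
The shift $n\mapsto n+1$ defines an automorphism of $\QQ$ and a compatible automorphism of $\E$. The latter commutes with $N$ and changes $\Lambda$ by a constant. So the values of $\Ind$ are shift invariant, that is, eventually constant. We regard $\Ind$ as a homomorphism to $\Z$.

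Embed $\HH$ into $L^2(\GG)\otimes H_\rho$ by the isometries $v_{\lambda,\rho}$. For $a\in\C[\GG]$ let $\pi(a)\in N$ be given by the compression of $a\otimes1$. Its part of degree $\mu$ is
\begin{equation}\label{epi}
\pi(a)_\mu(\bar\xi'\otimes\zeta')=\sum_f\overline{f^*(\xi\otimes\xi')}\otimes(f^\rho)^*(\zeta\otimes\zeta').
\end{equation}
Similarly, embed $\HH$ into $H_\rho\otimes L^2(\GG)$ by the isometries $v_{\rho,\lambda}$, and let $\pi'(b)\in N$ be given by the compression of right multiplication by $b$. Its homogeneous parts are expressed in the same way through $g$ and ${}^\rho g$.

\begin{lemma}\label{lLR}
The map $\pi$ extends to a unital $*$-homomorphism $A\to N$, and $\pi'$ is a unital antihomomorphism of $\C[\GG]$. There is a real bilinear form $\theta$ on $P\otimes\R$ such that
$$
\pi(a)_\mu\,\pi'(b)_\nu=e^{i\theta(\mu,\nu)}\,\pi'(b)_\nu\,\pi(a)_\mu\qquad(a,b\in\C[\GG]).
$$
\end{lemma}

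\bp
The projection onto $\HH$ comes from the family $e_{V_\lambda}=v_{\lambda,\rho}v_{\lambda,\rho}^*$. Lemma~\ref{lasym}(iii) gives $(f\otimes1)v_{\lambda+\mu,\rho}\approx(1\otimes v_{\lambda,\rho})f^\rho$ and $\sum_{\mu,f}f^\rho(f^\rho)^*\approx1$. Hence $e_{U\otimes V_\lambda}\approx1\otimes e_{V_\lambda}$. By \eqref{ecomm}, $\pi$ is multiplicative, and it is clearly contractive and $*$-preserving. The mirror argument shows that $\pi'$ is antimultiplicative.

Let $a$ and $b$ be coefficients of $U$ and $U'$. Write $\lambda=\lambda_1+\lambda_2$ with $\lambda_1,\lambda_2\to\infty$. For $f\colon V_{\lambda_1+\mu}\to U\otimes V_{\lambda_1}$ and $g\colon V_{\lambda_2+\nu}\to V_{\lambda_2}\otimes U'$ we have
\begin{equation}\label{efg}
f*g:=(f^{\lambda_2}\otimes1)\;{}^{\lambda_1+\mu}g\approx(1\otimes{}^{\lambda_1}g)\,f^{\lambda_2+\nu}.
\end{equation}
Indeed, after composing with the isometry $1\otimes v_{\lambda_1,\lambda_2}\otimes1$, both sides are close to $(f\otimes g)v_{\lambda_1+\mu,\lambda_2+\nu}$ by Lemma~\ref{lasym}(iii).

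Let $f$ and $g$ run through orthonormal bases. By the estimate after \eqref{emult}, we may compute $\pi'(b)_\nu\pi(a)_\mu$ and $\pi(a)_\mu\pi'(b)_\nu$ with the asymptotically orthonormal bases occurring on the two sides of \eqref{efg}. On the leg $\bar H_\lambda$ both products then involve $f*g$. To compare them on the leg $H_{\lambda+\rho}$, note that the definition of $\psi$ gives
$$
(f^\eta)^{\eta'}=\psi(\mu,\eta,\eta')f^{\eta+\eta'},\qquad{}^{\eta'}({}^\eta g)=\bar\psi(\eta',\eta,\nu)\,{}^{\eta'+\eta}g.
$$
Using \eqref{efg} for $f^\rho$ and $g$, we find that on this leg the two products involve $f^\rho*g$, multiplied respectively by
$$
\frac{\psi(\mu,\lambda_2,\rho)}{\psi(\mu,\rho,\lambda_2)\,\psi(\rho,\lambda_1+\mu,\nu)}\qquad\text{and}\qquad
\frac{\psi(\mu,\lambda_2+\nu,\rho)}{\psi(\mu,\rho,\lambda_2+\nu)\,\psi(\rho,\lambda_1,\nu)}.
$$
The ratio of the second factor to the first is $\psi(\mu,\nu,\rho)\bar\psi(\mu,\rho,\nu)\psi(\rho,\mu,\nu)$. This is a bicharacter in $(\mu,\nu)$, and it has a bilinear logarithm because $P$ is free.
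\ep

\begin{proposition}\label{ploc}
We have $\langle x,[D_\GG]\rangle=\Ind\pi_*(x)$ for all $x\in K_r(A)$.
\end{proposition}

\bp
Put $D_n=D_{\GG,-n-1}$. Since $D_n-D_\GG\in1\otimes B(H_S)$, the operators $D_n$ and $D_\GG$ have the same K-homology class and the same commutators with $\C[\GG]$. Identify $L^2(\GG)\otimes H_S$ with $\ell^2$, and put $B=\prod_n\K$ and $h=((D_n+i)^{-1})_n\in B$. The Hilbert $B$-module $\overline{hB}$ is $A$-invariant, because $ah=ha+h[D_\GG,a]h$ for $a\in\C[\GG]$. Its algebra of compact operators is $\overline{hBh}$.

Let $F=(D_n(1+D_n^2)^{-1/2})_n$ and $h_{\pm,t}=((D_n\pm i\sqrt{1+t^2})^{-1})_n$. Then $1-F^2=h^*h$, and
$$
[F,a]=-\frac1\pi\sum_\pm\int_0^\infty h_{\pm,t}\,[D_\GG,a]\,h_{\pm,t}\,dt.
$$
The integral converges in norm and lies in $\overline{hBh}$. So $(\overline{hB},F)$ is a Kasparov $(A,B)$-module, and each of its evaluations represents $[D_\GG]$.

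A weight $\mu\ne\rho$ of $V_\rho$ either satisfies $|\mu|<|\rho|$ or is not dominant. By Lemma~\ref{lsquare}, on the components of type $\lambda+\mu$ the operator $|D_n|$ tends to infinity with $n$, uniformly in $\lambda$. On $\HH_\lambda\otimes S_0$ we have $D_n=\cl(\lambda-n\rho)$. So for every $C$ and all large $n$, the spectral subspace $|D_n|\le C$ is $\bigoplus_{|\eta|\le C}\HH_{n\rho+\eta}\otimes S_0$. Hence the image of our module under $B\to\QQ$ is $\E\otimes S_0$, with the action $\pi$ and the bounded transform of $\cl(\Lambda)$.
\ep

\section{Index pairing}\label{sindex}

Recall that $R(G)=\Z[\chi_1,\dots,\chi_r]$. For representations $U_1,\dots,U_r$ put
$$
J(U_1,\dots,U_r)=\det(\partial\chi_{U_a}/\partial\chi_j)\in R(G).
$$
For a tuple $\mu=(\mu_1,\dots,\mu_r)\in P^r$ put $m(\mu)=\prod_am_{U_a}(\mu_a)$, $\det\mu=\det(\mu_a(h_j))$, $\Sigma\mu=\sum_a\mu_a$ and $\Pi_\mu=\sum_a[0,1]\mu_a$. For every $\lambda\in P$ let $a_\lambda=\sum_{w\in W}\det(w)e^{w\lambda}$ and $\chi_\lambda=a_{\lambda+\rho}/a_\rho\in R(G)$.

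\begin{lemma}\label{lcount}
For almost every $p\in P\otimes\R$,
$$
\sum_{\mu\in P^r}m(\mu)\sgn(\det\mu)\sum_{\lambda\in P\cap(p-\Pi_\mu)}\bar\chi_\lambda\,\chi_{\lambda+\rho+\Sigma\mu}=\pm J(U_1,\dots,U_r),
$$
with a sign depending only on $G$.
\end{lemma}

\bp
Denote the left side by $I(p)$. Consider the locally finite chain in which the singular cube $x\mapsto\lambda+\sum_ax_a\mu_a$ has coefficient $m(\mu)\bar\chi_\lambda\chi_{\lambda+\rho+\Sigma\mu}$. The identities
$$
\sum_\nu m_U(\nu)\chi_{\lambda+\nu}=\chi_U\chi_\lambda,\qquad\sum_\nu m_U(\nu)\bar\chi_{\lambda-\nu}=\chi_U\bar\chi_\lambda
$$
show that its faces $x_a=0$ cancel its faces $x_a=1$. So the chain is a cycle. Its degree at a generic point $p$ is $I(p)$, which is therefore independent of $p$.

Expanding the characters, we get for $\eta\in P$
$$
\bar a_\rho a_\rho\,I(p+\eta)=\sum_{w,w'\in W}c_{w,w'}\,e^{w'\eta-w\eta},
$$
with $c_{w,w'}\in\Z[P]$ independent of $\eta$. The left side does not depend on $\eta$. By linear independence of characters of $P$ with values in the fraction field of $\Z[P]$, it equals $\sum_wc_{w,w}$. A generic translate of $\Pi_\mu$ contains $|\det\mu|$ points of $P$. Hence $c_{w,w}=e^{w\rho}\,w(\mathcal J)$, where
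$$
\mathcal J=\sum_\mu m(\mu)\det\mu\;e^{\Sigma\mu}=\det(\partial_j\chi_{U_a}),\qquad\partial_je^\nu=\nu(h_j)e^\nu.
$$
The element $\mathcal J$ is $W$-antiinvariant, so $\sum_wc_{w,w}=a_\rho\mathcal J$. For the fundamental representations its highest term is $e^\rho$, so it equals $a_\rho$. By the chain rule $\mathcal J=a_\rho J$ in general. Finally, $\bar a_\rho=\pm a_\rho$.
\ep

\begin{proposition}\label{pindex}
For irreducible representations $U'_1,\dots,U'_l$, $l\ge0$, there is a homomorphism $\phi\colon K_*(A)\to\Z$ such that for all irreducible $U_1,\dots,U_k$
$$
\phi(\beta(U_1,\dots,U_k))=\begin{cases}0,&k+l<r,\\ \pm\dim_\GG J(U_1,\dots,U_k,U'_1,\dots,U'_l),&k+l=r.\end{cases}
$$
The sign does not depend on $\GG$ or on the representations. For $l=0$ we can take $\phi=\langle\,\cdot\,,[D_\GG]\rangle$.
\end{proposition}

\bp
\emph{Step 1: position operators.} We regard the operators $Y_I$ of Lemma~\ref{lY} as elements of $B(H)\otimes N$ by means of $\pi$. At the vertex $1_I$ of $[0,1]^k$ put $\delta(1_I)=Y_I^{-1}\Lambda Y_I-\Lambda$. Extend $\delta$ affinely to each simplex $x_{\sigma_1}\le\dots\le x_{\sigma_k}$, where $\sigma$ is an ordering of the $k$ letters. By Lemma~\ref{lY},
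\begin{equation}\label{edelta}
(\Lambda+\delta(x))Y_a=Y_a(\Lambda+\delta(x+e_a))\quad\text{whenever }x_a=0.
\end{equation}

By \eqref{epi}, for any $U$ the degree $\mu$ part of $\pi(U)$ is supported on the component of type $\lambda+\rho+\mu$ of $U\otimes V_{\lambda+\rho}$. So $\pi(U)^{-1}\Lambda\pi(U)-\Lambda$ equals $\mu$ on this component. Now decompose $U_{\sigma_1}\otimes\dots\otimes U_{\sigma_k}\otimes V_{\lambda+\rho}$ into \emph{path subspaces}, by tensoring $V_{\lambda+\rho}$ with one factor at a time and recording the change $\mu_a$ of highest weight caused by $U_a$. The vertices of the simplex of $\sigma$ correspond to the terminal segments of $\sigma$. So the formula for $Y_I$ shows that on this simplex $R_\sigma\delta(x)R_\sigma^{-1}$ equals $\sum_ax_a\mu_a$ on the path subspace with labels $(\mu_a)_a$. In particular $\delta(x)$ has degree zero.

The operators $(\iota\otimes\pi')(U'_b)$ are invertible, since the antipode is bijective. They satisfy \eqref{eRTT} with the inverse $R$-matrices. So the same construction gives operators $Y'_b$ and $\delta'(y)$, $y\in[0,1]^l$, described by path subspaces in which the factors stand to the right of $V_{\lambda+\rho}$. The operator $\delta(x)$ is a sum of products of homogeneous parts $\pi(a)_\mu$ of total degree zero, with matrix coefficients. By Lemma~\ref{lLR} it commutes with every $\pi'(b)_\nu$. Likewise $\delta'(y)$ commutes with every $\pi(a)_\mu$.

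\step{Step 2: definition of $\phi$.} As in \eqref{eglue}, the operators $Y'_b$ define a bundle $\V'$ of free $N$-modules over $\T^l$. Put
$$
\pi_y(a)=\sum_\mu\pi(a)_\mu\,e^{i\theta(\mu,\delta'(y))},\qquad a\in\C[\GG].
$$
On an eigenspace of $\delta'(y)$ with eigenvalue $\eta$ this is $\pi(a)$ conjugated by $e^{i\theta(\Lambda,\eta)}$. So the $\pi_y$ extend to a uniformly bounded, pointwise continuous family of homomorphisms of $A$. The degree $\nu$ part of the analogue of \eqref{edelta} reads
$$
(\nu+\delta'(y))(Y'_b)_\nu=(Y'_b)_\nu\,\delta'(y+e_b).
$$
Together with Lemma~\ref{lLR} it gives $\pi_y(a)Y'_b=Y'_b\pi_{y+e_b}(a)$ for $y_b=0$. Thus $A$ acts on $\V'$ by bounded endomorphisms. The action need not preserve the involution, which is irrelevant for K-theory. Using the top component, we define $\phi$ as the composition
$$
K_{r-l}(A)\to K_{r-l}(C(\T^l)\otimes N)\to K_r(N)\xrightarrow{\ \Ind\ }\Z,
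$$
and as zero in the other parity. For $l=0$ this is the pairing with $[D_\GG]$, by Proposition~\ref{ploc}.

\step{Step 3: a family index.} We may assume that $k+l\equiv r\bmod2$. Let $\V$ be the bundle of $N$-modules over $\T^{k+l}$ glued by $\pi_y(Y_a)$ and $Y'_b$, with the scalar factors from \eqref{eglue}. Up to an orientation sign, $\phi(\beta(U_1,\dots,U_k))$ is the value of $\Ind$ on the top component of $\V$. By Step 1, for $p\in P\otimes\R$ the operators
\begin{equation}\label{efamily}
\cl(\Lambda+\delta(x)+\delta'(y)-p)
\end{equation}
are compatible with the gluing. Locally they differ from $\cl(\Lambda)$ by a bounded norm-continuous term. So they are a bounded perturbation of the compression of $\cl(\Lambda)$ by an idempotent representing $\V$, and our number is the rank of the top component of their family index.

Here the index is that of the part between the two chiralities if $r$ is even. If $r$ is odd, it is the index over $\T^{k+l}\times\R$ of \eqref{efamily} plus $it$, $t\in\R$. In both cases it depends only on the Fredholm family, and not on a metric on $\V$.

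On a product of two simplices the module is a constant direct sum of joint eigenspaces. They are labelled by $\eta\in P$ and $\mu=(\mu_1,\dots,\mu_{k+l})$, and on each of them \eqref{efamily} equals
$$
\cl\Big(\eta+\sum_az_a\mu_a-p\Big),\qquad z=(x,y).
$$
We claim that the rank of this eigenspace is the sequence
\begin{equation}\label{erank}
m(\mu)\,\dim H_\lambda\,\dim H_{\lambda+\rho+\Sigma\mu},\qquad\lambda=n\rho+\eta,
\end{equation}
where $m(\mu)$ is the product of the $k+l$ weight multiplicities. For $l=0$ this follows from the fusion rules. In general apply \eqref{efg} with $\lambda+\rho$ in place of $\lambda$, taking for $U$ and $U'$ the ordered tensor products of the left and right factors. Choose the bases $\{f\}$ and $\{g\}$ adapted to the path subspaces. By Lemma~\ref{lasym}(ii) and (iii), the maps $f\mapsto f^{\lambda_2}$ and $g\mapsto{}^{\lambda_1}g$ asymptotically preserve path subspaces. By \eqref{efg}, $f*g$ therefore lies asymptotically both in the left path subspace of $f$ and in the right one of $g$. The morphisms $f*g$ give an asymptotically orthogonal decomposition of $U\otimes V_{\lambda+\rho}\otimes U'$, and \eqref{erank} follows.

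Choose $p$ generic. If $k+l<r$, the family is everywhere invertible, so its index is zero. If $k+l=r$, it is invertible except at the finitely many solutions of $\eta+\sum_az_a\mu_a=p$. These are interior to the products of simplices and have $\det\mu\ne0$. Near each solution the family is the Bott element composed with an affine isomorphism. It contributes $\sgn(\det\mu)$ times \eqref{erank}, up to a universal sign. The total is $\dim_\GG$ applied to the sum in Lemma~\ref{lcount} at the point $n\rho+p$.
\ep

\begin{theorem}\label{tmain}
Let $\GG$ be any compact quantum group with the fusion rules of $G$. Then
$$
\gamma_\GG\,[D_\GG]=[D]\quad\text{in }KK_r(C(G),\C),
$$
and $\gamma_\GG$ induces a split injection $K^*(G)\to K_*(C_r(\GG))$. Moreover, the pairing of $[D_\GG]$ with $\beta(U_1,\dots,U_k)$ is zero for $k<r$ and equals $\pm\dim_\GG J(U_1,\dots,U_r)$ for $k=r$.
\end{theorem}

\bp
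The last statement is the case $l=0$ of Proposition~\ref{pindex}. It shows that $\langle\beta_I,[D_\GG]\rangle$ is $\pm1$ for $I=\{1,\dots,r\}$ and zero otherwise, with the same sign as for $\GG=G$. Since $K^*(G)$ is free with basis $(\beta_I)_I$, the universal coefficient theorem gives $\gamma_\GG[D_\GG]=[D]$.

For $I'\subset\{1,\dots,r\}$ let $\phi_{I'}$ be the homomorphism defined by the representations $V_{\varpi_j}$, $j\notin I'$. By Proposition~\ref{pindex}, $\phi_{I'}(\beta_I)=\pm\delta_{I,I'}$ whenever $|I|\le|I'|$. So the matrix $(\phi_{I'}(\beta_I))$ is triangular with diagonal entries $\pm1$. It is invertible over $\Z$, which gives the splitting.
\ep

In particular $[D_\GG]$ generates an infinite cyclic direct summand of $KK_r(C_r(\GG),\C)$. By Remark~\ref{rNagy}, the case $\GG=G_q$ is the main result of \cite{NT2}.

\section{KK-equivalence}\label{skk}

Let $F$ be the unitary fiber functor on $(\Rep G_q)^\omega$ that defines $\GG$. A set of simple roots defines a Levi subgroup $M_q\subset G_q$ containing $T$. We call it \emph{small} if every connected component of its Dynkin diagram either is a single vertex or lies in a simple factor with parameter $q=1$.

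\begin{theorem}\label{tkk}
If $F$ factors through a unitary fiber functor on $(\Rep M_q)^\omega$ for a small Levi subgroup $M_q$, then $\gamma_\GG$ is a KK-equivalence.
\end{theorem}

\bp
It suffices to show that $A$ satisfies the universal coefficient theorem and that $K_*(A)$ is generated by $2^r$ elements. The split injection of Theorem~\ref{tmain} is then onto. We use the triangulated structure of equivariant KK-theory \cite{MN,NV}.

\step{Step 1: a resolution.} Let $\Gamma=G_q\times G_q$ act on $B_0=C(G_q)$ by left and right translations, the first factor having the opposite coproduct. A central copy $Z\subset\Gamma$ of the center of $G$ acts trivially. For $\Gamma/Z$-algebras the groups $KK^\Gamma$ are graded by the characters of $Z$, with $KK^{\Gamma/Z}$ in degree zero. For an irreducible representation $Y$ of $\Gamma$, the $\Gamma/Z$-algebra $\End(Y)$ is $\Gamma$-equivariantly Morita equivalent to $\C$. So for a $\Gamma/Z$-algebra $B$, every homogeneous element of $K_0^\Gamma(B)$ is represented by a morphism $\End(Y)\to B$ in $KK^{\Gamma/Z}$, for a suitable $Y$.

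The equivariant $B_0$-modules correspond to representations of $G_q$. Thus $K_1^\Gamma(B_0)=0$, and $K^\Gamma_0(B_0)=R(G)$ is the quotient of $R(\Gamma)\cong R(G)\otimes R(G)$ by the homogeneous regular sequence $\chi_j\otimes1-1\otimes\chi_j$. Realizing its Koszul resolution term by term, we get exact triangles
\begin{equation}\label{etri}
B_{k+1}\to C_k\to B_k,\qquad0\le k\le r,
\end{equation}
in $KK^{\Gamma/Z}$. Here $C_k$ is a sum of $\binom rk$ algebras $\End(Y)$, and $K_*^\Gamma(C_k)\to K_*^\Gamma(B_k)$ is the surjection of the $k$th term of the resolution onto the $k$th syzygy.

\step{Step 2: vanishing of $B_{r+1}$.} Yamashita \cite{Ya} proved that the evaluation maps of the field $(C(G_q))_q$ are $KK^{T\times T}$-equivalences. We apply this to each simple factor, recalling that $G_q\cong G_{q^{-1}}$. Together with \cite{Mc} it shows that $K_*^{T\times T}(B_0)$ is $R(T)\otimes_{R(G)}R(T)$, generated by the unit. Since $R(T)$ is free over $R(G)$ \cite{St}, the complex $K_*^{T\times T}(C_\bullet)$ is a resolution of this module. By induction on $k$, the group $K_*^{T\times T}(B_k)$ is its $k$th syzygy. So $K_*^{T\times T}(B_{r+1})=0$.

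By \eqref{etri} and the same equivalence, $B_{r+1}\rtimes(T\times T)$ satisfies the universal coefficient theorem, so it is KK-contractible. Takai duality and the strong Baum--Connes property of $\Z^{2r}$ \cite{MN} now give $B_{r+1}\cong0$ in $KK^{T\times T}$.

Since $M_q$ is small, $M_q\times M_q$ is a finite central quotient of a product of groups $H$, each of which is a compact connected Lie group or a group $SU_{q_i}(2)$. Let $T_H$ be the maximal torus of $H$. Then $\C$ is a retract of $C(H/T_H)$. In the first case this holds in $KK^H$, by the Dolbeault operator \cite{At2}. In the second case it holds in the KK-theory of the Drinfeld double, by \cite[Section~4]{Vo}. Taking ordinary or braided \cite{NV} tensor products, one factor at a time, we see that every object of the equivariant category is a retract of the one induced from its restriction to the maximal torus. So the identity of $B_{r+1}$ vanishes over this product of groups. It therefore vanishes in the degree zero summand, that is, $B_{r+1}\cong0$ in $KK^{\mathbb K}$ for $\mathbb K=(M_q\times M_q)/Z$.

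\step{Step 3: change of fiber functor.} We write $F$ also for the functor on $(\Rep M_q)^\omega$. The irreducible representations of $\mathbb K$ are the products $\bar V\boxtimes V'$ of irreducible $M_q$-modules of equal degree in $P/Q$. The cocycles $\bar\omega$ and $\omega$ cancel on them. So $\bar V\boxtimes V'\mapsto\overline{F(V)}\otimes F(V')$ is a unitary fiber functor on $\Rep\mathbb K$.

By \cite[Section~8]{Vo}, monoidally equivalent compact quantum groups have equivalent triangulated KK-categories. The equivalence applies the new fiber functor to the spectral subspaces of an algebra and takes the reduced completion. Forgetting the action afterwards, we obtain a triangulated functor $\Psi\colon KK^{\mathbb K}\to KK$.

It sends $\C[G_q]$ to $\bigoplus_\lambda\bar H_\lambda\otimes H_\lambda$ with the product \eqref{emult}. This is the $*$-algebra $\C[\GG]$, since the phases which $\omega$ introduces into the conjugate equations cancel between the two legs. The Haar state is faithful on the completion, as it is a faithful state of $B_0^{\mathbb K}$ composed with a faithful conditional expectation. Hence $\Psi(B_0)=A$.

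For an irreducible representation $Y=\bar V\boxtimes V'$ of $\Gamma$, twisting changes the product on $Y\otimes\bar Y$ only by a phase. So $\Psi(\End(Y))$ is the matrix algebra $\End(\overline{F(V)}\otimes F(V'))$. Applying $\Psi$ to \eqref{etri}, we find that $A$ is obtained from $2^r$ matrix algebras by exact triangles. Both required properties follow.
\ep

\begin{corollary}
If $\GG$ has the same fusion rules and dimensions of representations as $G$, then $\gamma_\GG$ is a KK-equivalence between $C(G)$ and $C_r(\GG)$ under which $[D_\GG]$ corresponds to $[D]$.
\end{corollary}

\bp
Let $M\subset G_q$ be the product of the simple factors with $q=1$ and the maximal tori of the others. It is a small Levi subgroup, and by \cite{To} it is the maximal Kac quantum subgroup of the coamenable quantum group $G_q$. By \cite[Theorem~3.1]{NY3}, every unitary tensor functor on $\Rep G_q$ that defines the classical dimension function factors through $\Rep M$.

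We can regard $F$ as such a functor, with values in $P/Q$-graded Hilbert spaces with associator $\bar\omega$. The resulting functor on $\Rep M$ preserves the grading, because every irreducible $M$-module occurs in an irreducible $G_q$-module. Twisting back by $\omega$ gives the factorization required in Theorem~\ref{tkk}.
\ep

\begin{remark}
If $G$ is a product of copies of $SU(2)$, Theorem~\ref{tkk} applies to every $\GG$. It also applies to noncoamenable quantum groups for every $G$. Indeed, if $n$ is even and $4\le n\le q_i+q_i^{-1}$, then $\Rep SU_{q_i}(2)$ has a unitary fiber functor under which the fundamental representation has dimension $n$ \cite{BRV}. Composing it with the restriction from $G_q$ gives a fiber functor with nonclassical dimensions, which factors through the Levi subgroup of $\alpha_i$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{At1} M.F. Atiyah, \emph{On the K-theory of compact Lie groups}, Topology {\bf4} (1965).

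\bibitem{At2} M.F. Atiyah, \emph{Bott periodicity and the index of elliptic operators}, Quart. J. Math. Oxford {\bf19} (1968).

\bibitem{BGN} S. Bhattacharjee, O. Giselsson and S. Neshveyev, \emph{Cartan subproduct systems}, arXiv:2512.17690.

\bibitem{BRV} J. Bichon, A. De Rijdt and S. Vaes, \emph{Ergodic coactions with large multiplicity and monoidal equivalence of quantum groups}, Comm. Math. Phys. {\bf262} (2006).

\bibitem{DS} L. De Sadeleer, \emph{Deformations of spectral triples and their quantum isometry groups via monoidal equivalences}, Lett. Math. Phys. {\bf107} (2017).

\bibitem{FHT} D.S. Freed, M.J. Hopkins and C. Teleman, \emph{Loop groups and twisted K-theory II}, J. Amer. Math. Soc. {\bf26} (2013).

\bibitem{FR} I.B. Frenkel and N.Yu. Reshetikhin, \emph{Quantum affine algebras and holonomic difference equations}, Comm. Math. Phys. {\bf146} (1992).

\bibitem{Ho} L. Hodgkin, \emph{On the K-theory of Lie groups}, Topology {\bf6} (1967).

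\bibitem{Jo} B.P.A. Jordans, \emph{A classification of $SU(d)$-type C$^*$-tensor categories}, Internat. J. Math. {\bf25} (2014).

\bibitem{KL} D. Kazhdan and G. Lusztig, \emph{Tensor structures arising from affine Lie algebras III, IV}, J. Amer. Math. Soc. {\bf7} (1994).

\bibitem{KW} D. Kazhdan and H. Wenzl, \emph{Reconstructing monoidal categories}, Adv. Soviet Math. {\bf16} (1993).

\bibitem{Ko} B. Kostant, \emph{A cubic Dirac operator and the emergence of Euler number multiplets of representations for equal rank subgroups}, Duke Math. J. {\bf100} (1999).

\bibitem{MW} L. Martirosyan and H. Wenzl, \emph{Reconstruction of tensor categories of type $G_2$}, arXiv:2510.09922.

\bibitem{Mc} J. McLeod, \emph{The Kunneth formula in equivariant K-theory}, Lecture Notes in Math. {\bf741}, Springer, 1979.

\bibitem{MN} R. Meyer and R. Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology {\bf45} (2006).

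\bibitem{Na} G. Nagy, \emph{Deformation quantization and K-theory}, Contemp. Math. {\bf214} (1998).

\bibitem{NT1} S. Neshveyev and L. Tuset, \emph{The Dirac operator on compact quantum groups}, arXiv:math/0703161.

\bibitem{NT2} S. Neshveyev and L. Tuset, \emph{K-homology class of the Dirac operator on a compact quantum group}, arXiv:1102.0248.

\bibitem{NY1} S. Neshveyev and M. Yamashita, \emph{Twisting the $q$-deformations of compact semisimple Lie groups}, arXiv:1305.6949.

\bibitem{NY2} S. Neshveyev and M. Yamashita, \emph{Poisson boundaries of monoidal categories}, arXiv:1405.6572.

\bibitem{NY3} S. Neshveyev and M. Yamashita, \emph{Classification of non-Kac compact quantum groups of $SU(n)$ type}, arXiv:1405.6574.

\bibitem{NV} R. Nest and C. Voigt, \emph{Equivariant Poincar\'e duality for quantum group actions}, J. Funct. Anal. {\bf258} (2010).

\bibitem{Sl} S. Slebarski, \emph{Dirac operators on a compact Lie group}, Bull. London Math. Soc. {\bf17} (1985).

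\bibitem{St} R. Steinberg, \emph{On a theorem of Pittie}, Topology {\bf14} (1975).

\bibitem{To} R. Tomatsu, \emph{A characterization of right coideals of quotient type and its application to classification of Poisson boundaries}, Comm. Math. Phys. {\bf275} (2007).

\bibitem{TW} I. Tuba and H. Wenzl, \emph{On braided tensor categories of type BCD}, arXiv:math/0301142.

\bibitem{VV} S. Vaes and R. Vergnioux, \emph{The boundary of universal discrete quantum groups, exactness, and factoriality}, Duke Math. J. {\bf140} (2007).

\bibitem{Vo} C. Voigt, \emph{The Baum--Connes conjecture for free orthogonal quantum groups}, Adv. Math. {\bf227} (2011).

\bibitem{Ya} M. Yamashita, \emph{Equivariant comparison of quantum homogeneous spaces}, arXiv:1109.2991.

\end{thebibliography}

\end{document}
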